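\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
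\newcommand{\Fb}{\overline F}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ac}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\Hsc}{H_{\mathrm{sc}}}
\newcommand{\Had}{H_{\mathrm{ad}}}

\calclayout

\begin{document}

\begin{abstract}
We prove a Frobenius--Schur formula for all connected reductive groups over $p$-adic fields. It expresses the parity of a self-dual or conjugate self-dual discrete series representation as an explicit integral of the regular germs of its character at squares. For representations of finite length, the same integral is a Lefschetz number. As applications, we show that transfer along inner twists of odd order preserves the parity, and we give new proofs of the theorems of Prasad--Ramakrishnan and Takanashi on inner forms of $\GL_n$.
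\end{abstract}

\title[A Frobenius--Schur formula]{A FROBENIUS--SCHUR FORMULA FOR REDUCTIVE GROUPS OVER $p$-ADIC FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a $p$-adic field and $G$ a connected reductive group over $F$. Let $G'=G\sqcup\tG$ be an algebraic group over $F$ with two components, and suppose that there is an element $\tau\in\tG(F)$. An irreducible representation $\pi$ of $G(F)$ is conjugate self-dual if $\pi^\tau\cong\pi^\vee$. It then has a parity $c(\pi)=\pm1$, and we put $c(\pi)=0$ otherwise. When $G'=G\times\Zbb/2\Zbb$, the values $1$ and $-1$ mean that $\pi$ is orthogonal and symplectic, respectively.

If $G(F)$ is compact, the formula of Frobenius and Schur, in its twisted form (see \cite{KM}), reads the parity off the character:
\begin{equation}\label{FS}
c(\pi)=\int_{\tG(F)}\Theta_\pi(x^2)\,dx.
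\end{equation}
For noncompact groups the parity has been studied by other means. Prasad \cite{Pr1} used Whittaker models, Roche and Spallone \cite{RS} used Jacquet modules, and Mishra \cite{Mis} treated certain supercuspidal representations of depth zero. For real groups, see Adams \cite{Ada}. The discrete series of inner forms of $\GL_n$ are completely understood.

\begin{theorem}[Prasad--Ramakrishnan \cite{PR}, Takanashi \cite{Tak}]\label{known}
Let $D$ be a $p$-adic division algebra of index $d$ and invariant $r/d$, and put $n=md$. Let $\pi$ be a discrete series representation of $\GL_m(D)$ with Langlands parameter $\phi$. Suppose that $\pi$ is self-dual, or that it is conjugate self-dual for the pair attached in \cite{Tak} to a quadratic extension. Then
$$c(\pi)=\bigl((-1)^{n-1}c(\phi)\bigr)^{mr}.$$
\end{theorem}

Mieda \cite{Mie} had obtained a part of the conjugate self-dual case from $p$-adic geometry. The proofs in \cite{PR,Tak} depend on the global multiplicity one theorem, which is not available for general groups. Prasad and Ramakrishnan ask in their introduction how the parity behaves for an arbitrary group with an arbitrary involution.

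In this paper we find the analog of \eqref{FS} in that generality. It is not enough to integrate over the regular elliptic classes, as one does in the orthogonality relations. For the Steinberg representation of $\PGL_2(F)$ this would give $-1$, although the representation is orthogonal. The missing terms come from elements whose squares are singular.

We need some notation for the statement. Let $x\in\tG(F)$ be semisimple, and let $H$ be the connected centralizer of $x^2$ in $G$. Then $x$ acts on $H$ by an automorphism of order at most two. We call $x$ \emph{split} if it inverts a maximal torus of the derived group of $H$. We call it \emph{elliptic} if the part of the center of $H$ that it fixes is anisotropic modulo the center of $G$. Let $\Xc$ be the conjugacy class of $x$ under the algebraic group $H$. The classes $\Xc$ of split elliptic elements, up to $G(F)$-conjugacy, form a measure space $\Gamma$. Its pieces of the largest dimension consist of regular elliptic classes.

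For a regular nilpotent orbit $\Oc$ of $H(F)$, let $c_\Oc(\Theta_\pi,x^2)$ be the corresponding coefficient in the local character expansion at $x^2$. In Definition \ref{weight} we define a weight $w(\Xc,\Oc)$ by a finite sum which depends only on $(H,\Xc,\Oc)$. Let $D(x)$ be the Weyl discriminant. Finally, let $A^+$ and $A^-$ be the largest subtori of the split center of $G$ which are fixed and inverted by $\tau$, respectively.

\begin{theorem}[Main Theorem]\label{main}
Let $\pi$ be a discrete series representation of $G(F)$ which is trivial on the squares in $A^+(F)$. Then
$$2^{\dim A^-}c(\pi)=\int_\Gamma D(x)\sum_{\Oc\ \mathrm{regular}}w(\Xc,\Oc)\,c_\Oc(\Theta_\pi,x^2)\,d\Xc .$$
The integral converges absolutely once the terms belonging to $G(\Fb)$-conjugate points of $\Gamma$ have been added together.
\end{theorem}

Every conjugate self-dual representation satisfies the condition on $A^+$. There is no restriction on $p$, on the ramification of $G$, or on the inner form, and no case of the local Langlands correspondence is assumed. For $\PGL_2$ and its inner form the theorem says that
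$$c(\pi)=\int_{\mathrm{ell}}D(x)\Theta_\pi(x^2)\,dx+2\dim\mathrm{Wh}(\pi),$$
where $\mathrm{Wh}(\pi)$ is the space of Whittaker functionals. In general the weights really depend on $\Oc$; see Example \ref{SL3}.

Since the formula is linear in the character, it can be combined with character identities. Here is a consequence.

\begin{corollary}\label{introcor}
Let $G'_b$ be the twist of $G'$ by a class $b\in H^1(F,G)$ which has odd order and is fixed by $\tau$. Let $\pi$ and $\pi_b$ be discrete series representations of $G(F)$ and $G_b(F)$ whose characters agree at stably conjugate strongly regular elements. Then $c(\pi)=c(\pi_b)$.
\end{corollary}

We prove the same for sums over packets in Theorem \ref{odd}. We also deduce Theorem \ref{known} from the main theorem and known results on periods, without globalizing $\pi$. For general $G$ we do not evaluate the integral in terms of the Langlands parameter, so that part of the question in \cite{PR} is not answered here.

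Integral formulas involving regular germs go back to Waldspurger \cite{Wa2}. General conjectures on them are due to Prasad \cite{Pr2} and Wan \cite{Wan}. The result closest to ours is the twisted local trace formula of Beuzart-Plessis and Wan \cite{BW2} for coregular symmetric pairs. Our problem concerns the pair $(G\times G,G)$ twisted by an interchange of the factors. This pair is coregular when $\tau$ is a Galois involution, in which case there are no singular terms. For ordinary self-duality it is not coregular unless $G$ is a torus. Our proof does not use a local trace formula.

\subsection*{Outline of the proof}

\begin{enumerate}
\item In Section 1 we replace $c(\pi)$ by the Lefschetz number $\nu(\pi)$ of $\tau$ on the homology of $\pi\otimes\pi^\tau$. The resolution of Schneider and Stuhler \cite{SS} writes it as a limit of functionals of $\Theta_\pi$. We also compute it on induced representations.

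\item In Section 2 we define the integral and study how it scales near a semisimple element. The terms of the critical degree, which would make it diverge, cancel in Galois cohomology.

\item In Section 3 we evaluate $\nu$ on a family of quasi-characters which realizes all germs. They are built from rapidly oscillating functions, as in Howe's Kirillov theory \cite{How}. We let the level of the resolution grow together with the frequency. Then only a fixed finite part of the building contributes, and the answer is exact. It is a counterpart of Lusztig's formula \cite{Lus} for finite symmetric spaces.

\item In Section 4 we compare the two sides by induction on the dimension of centralizers. The applications are in Section 5.
\end{enumerate}

\subsection*{Notations}
Representations are complex and smooth. We fix a uniformizer $\varpi$ of $F$, with $|\varpi|=q^{-1}$, and a nontrivial additive character $\psi$. Gothic letters denote the $F$-points of Lie algebras, and $\fh'$ is the derived algebra of $\fh$. We write $A_M$ for the split center of a group $M$, and $N(M)$ for the number of its positive absolute roots. For semisimple $x\in G'(F)$, the connected centralizer of $x$ in $G$ is $G_x$, and $D(x)=|\det(1-\Ad x\mid\fg/\fg_x)|$. A superscript $x$ denotes the full subgroup of fixed points.

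We fix a nondegenerate $G'$-invariant symmetric form $B$ on $\fg$. Nondegenerate subspaces carry their self-dual measures, which we transfer to the corresponding groups by the exponential map. The dual of a lattice $L$ with respect to $\psi\circ B$ is $L^\perp$.

We also fix cocompact lattices $\Lambda\subset A^+(F)^2$ and $\Lambda^-\subset A^-(F)$, and put $\Lambda_0=\Lambda\Lambda^-$. \emph{All representations of $G(F)$ are trivial on $\Lambda$, and all functions on $G(F)$ are $\Lambda$-invariant.} An element is called compact if it lies in a compact subgroup of $G(F)/\Lambda$.

\section{The parity as a Lefschetz number}

\subsection{Basic definitions}

Let $(\pi,V)$ be a representation of finite length with a central character. We let $G'(F)$ act on $\Pi=V\otimes V$ by
$$g(v\otimes v')=\pi(g)v\otimes\pi(\tau^{-1}g\tau)v',\qquad x(v\otimes v')=\pi(x\tau)v'\otimes\pi(\tau^{-1}x)v$$
for $g\in G(F)$ and $x\in\tG(F)$. The group $\Lambda_0$ acts trivially. Write $H_i$ for the derived functors of coinvariants on smooth representations. The spaces in the following definition are finite-dimensional and almost all zero, by the proof of Lemma \ref{building} below.

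\begin{definition}
We put
$$\nu(\pi)=2^{\dim A^-}\sum_i(-1)^i\tr\bigl(\tau\mid H_i(G(F)/\Lambda_0,\Pi)\bigr).$$
\end{definition}

\begin{lemma}\label{discrete}
If $\pi$ is in the discrete series, then $\nu(\pi)=2^{\dim A^-}c(\pi)$.
\end{lemma}

\begin{proof}
The dual of $H_i$ is an $\mathrm{Ext}^i$ between two discrete series representations, computed with a fixed character of $\Lambda_0$. It vanishes for $i>0$ by \cite{Mey}. The dual of $H_0$ is the space of pairings with $\langle\pi(\tau g\tau^{-1})v,\pi(g)v'\rangle=\langle v,v'\rangle$. It has dimension one or zero according as $\pi$ is conjugate self-dual or not. The parity is defined by $\langle\pi(\tau^2)v',v\rangle=c(\pi)\langle v,v'\rangle$, so it is the eigenvalue of $\tau$.
\end{proof}

\subsection{A formula on the building}

Let $\Bc$ be the reduced building of $G$, on which $G'(F)$ acts. For a facet $\sigma$, let $G_\sigma$ and $\tG_\sigma$ be the sets of elements of $G(F)$ and $\tG(F)$ which stabilize it. Let $\epsilon_\sigma$ be the orientation character. We use the compact open subgroups $U_\sigma^{(e)}$ of \cite[I.2]{SS}. They are permuted by $G'(F)$ and have the following properties.

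\begin{itemize}
\item[(U1)] Given $\sigma$ and a lattice $L\subset\fg$, there is a constant $c$ such that $\exp(\varpi^{e+c}L)\subset U_\sigma^{(e)}\subset\exp(\varpi^{e-c}L)$ for all large $e$.
\item[(U2)] For any subgroup $K$ of $G(F)$, the facets with $U_\sigma^{(e)}\subset K$ form a convex subcomplex.
\item[(U3)] For a special vertex $o$, the representations generated by their $U_o^{(e)}$-fixed vectors form a finite product of Bernstein components. For such a representation $V$, the chain complex of $\Bc$ with coefficients $\sigma\mapsto V^{U_\sigma^{(e)}}$ is a resolution of $V$.
\end{itemize}
The first two properties follow from the description of $U_\sigma^{(e)}$ by root subgroups. For the third, see \cite[I.3 and Theorem II.3.1]{SS}.

For a distribution $\Theta$, let $\Theta_{\sigma,e}$ be the function obtained by averaging its left translates over $U_\sigma^{(e)}$. If $\Theta$ is invariant, we put
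\begin{equation}\label{nue}
\nu_e(\Theta)=2^{\dim A^-}\sum_{\sigma\bmod G(F)}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma/\Lambda_0)}\int_{\tG_\sigma/\Lambda_0}\epsilon_\sigma(x)\,\Theta_{\sigma,e}(x^2)\,dx .
\end{equation}
Thus $\nu_e(\Theta)=\Theta(\varphi_e)$ for a function $\varphi_e\in C_c^\infty(G(F)/\Lambda)$ supported on compact elements. If $\nu_e(\Theta)$ is constant for large $e$, we denote its value by $\nu(\Theta)$.

\begin{lemma}\label{building}
If $V$ is generated by its $U_o^{(e)}$-fixed vectors, then $\nu(\pi)=\nu_e(\Theta_\pi)$.
\end{lemma}

\begin{proof}
Write $V_\sigma$ for the space of $U_\sigma^{(e)}$-fixed vectors, and put $\Pi_\sigma=V_\sigma\otimes V_{\tau^{-1}\sigma}$. Consider the inclusions of chain complexes
$$C_*(\Bc,\Pi_\sigma)\to C_*(\Bc,V_\sigma\otimes V)\to C_*(\Bc,\Pi).$$
Their composite is $G'(F)$-equivariant. The first map is an isomorphism on $G(F)$-coinvariants, since $\Pi_\sigma$ is the space of $U^{(e)}_\sigma$-invariants in $V_\sigma\otimes V$. The other two complexes are projective resolutions of $\Pi$ over $G(F)/\Lambda_0$, by (U3) and the contractibility of $\Bc$. So we may compute the Lefschetz number on the finite-dimensional complex $\bigoplus_{\sigma\bmod G(F)}(\Pi_\sigma\otimes\epsilon_\sigma)_{G_\sigma}$. The trace of $x\in\tG_\sigma$ on $\Pi_\sigma$ is $\tr(\pi(x^2)\mid V_\sigma)=(\Theta_\pi)_{\sigma,e}(x^2)$. This gives \eqref{nue}.
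\end{proof}

\subsection{Parabolic induction}

For a Levi subgroup $M$, let $\tM(F)$ be the set of $x\in\tG(F)$ which normalize $M$ and invert $A_M/A_G$. It is either empty or a single coset of $M(F)$. In the second case it defines a group $M'=M\sqcup\tM$ with the same torus $A^+$, and hence a functional $\nu^M$. In the first case we put $\nu^M=0$.

\begin{lemma}\label{induction}
For an irreducible representation $\rho$ of $M(F)$, we have $\nu(\Ind_P^G\rho)=\nu^M(\rho)$, where the induction is normalized.
\end{lemma}

\begin{proof}
The representation $\Pi$ is the space of sections of a $G'(F)$-equivariant sheaf on the set of pairs $(P_1,P_2)$, with $P_1$ conjugate to $P$ and $P_2$ conjugate to $\tau P\tau^{-1}$. An element $x\in\tG(F)$ sends $(P_1,P_2)$ to $(xP_2x^{-1},xP_1x^{-1})$. Filter $\Pi$ by the dimension of the $G(F)$-orbits. Only the orbits stable under $\tau$ contribute to the Lefschetz number.

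On such an orbit, some $x\in\tG(F)$ interchanges $P_1$ and $P_2$. We may assume that $x$ normalizes a Levi factor $L$ of $P_1\cap P_2$, and then $x^2\in L(F)$. Apply Shapiro's lemma and take coinvariants under the unipotent radical of $P_1\cap P_2$. The contribution becomes the Lefschetz number of $x$ on $H_*(L(F)/\Lambda_0,\rho_L\otimes\rho_L)$. Here $\rho_L$ is a twist of a Jacquet module of $\rho$, and $L(F)\sqcup xL(F)$ acts as in Subsection 1.1. A composition series reduces us to the case of irreducible $\rho_L$, since $x$ interchanges the off-diagonal terms.

If $x$ fixes a nontrivial subtorus of $A_L/A_G$, there is an infinite cyclic discrete central subgroup of $L(F)/\Lambda_0$ which commutes with $x$. It acts by scalars, so the Hochschild--Serre spectral sequence shows that the Lefschetz number is zero. Otherwise $x$ inverts $A_L/A_G$. Then $P_2$ is opposite to $P_1$, so we may take $L=M$, $\rho_L=\rho$ and $x\in\tM(F)$. Inversion has Lefschetz number $2^k$ on the homology of $\Zbb^k$. The same spectral sequence, with $k=\dim A_M/A_G$, now gives $\nu^M(\rho)$.
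\end{proof}

\section{The geometric side}

\subsection{Results from harmonic analysis}

Let $y\in G(F)$ be semisimple. Put $H=G_y$, and write $\fh=\fz\oplus\fh'$ with $\fz$ the center. We give every adjoint orbit in $\fh'$ its Kirillov--Kostant measure, which is $|\det(\ad X\mid\fh/\ft)|^{1/2}dh/dt$ for a regular semisimple $X$ with centralizer $T$. Let $\hmu_X$ and $\hmu_\Oc$ be the Fourier transforms of the orbit of $X$ and of a nilpotent orbit $\Oc$.

Following \cite{Wa2}, a quasi-character is an invariant function $\Theta$ on the regular set which has an expansion $\Theta(ye^W)=\sum_\Oc c_\Oc(\Theta,y)\hmu_\Oc(W)$ near every semisimple $y$. Quasi-characters on Lie algebras are defined in the same way. If $\theta$ is a quasi-character supported in a small invariant neighborhood of $0$ in $\fh$, let $I_y\theta$ be the quasi-character supported near the class of $y\Lambda$ with
$$I_y\theta(ye^W)=D(y)^{-1/2}\sum_{g\in G^y(F)/H(F)}\theta(\Ad(g)W).$$
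For a function $\theta$ on a Lie algebra, we write $\theta^s(W)=\theta(\varpi^{-s}W)$. \emph{The integer $s$ will always be even.}

We use three known results.

\begin{itemize}
\item[(A)] (Harish-Chandra \cite{HC}.) Characters are quasi-characters. We have $\hmu_\Oc^s=q^{-s\dim\Oc/2}\hmu_\Oc$. Near $0$, and locally uniformly in the regular element $X$, we have $\hmu_X=\sum_\Oc\Gamma_\Oc(X)\hmu_\Oc$. The Shalika germs $\Gamma_\Oc$ are locally constant and linearly independent.

\item[(B)] (Shelstad \cite{She}, Kottwitz \cite{Ko2}.) If $\Oc$ is regular, each regular semisimple stable class contains one $H(F)$-class on which $\Gamma_\Oc=1$, and $\Gamma_\Oc=0$ on the others.

\item[(C)] (Waldspurger \cite[1.2]{Wa1}, with the fundamental lemma \cite{Ngo}.) Consider an endoscopic datum for the simply connected group $\Hsc$ whose endoscopic group is a torus $T_0$. Let $\Delta$ be its transfer factor, without the discriminant term. There is a constant $\gamma\ne0$ such that, for regular $X_0\in\ft_0$ and $W\in\fh'$,
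$$\sum_X\Delta(X_0,X)\hmu_X(W)=\frac{\gamma}{|\det(\ad W\mid\fh/\fh_W)|^{1/2}}\sum_{W_0\in\ft_0}\Delta(W_0,W)\psi(B(X_0,W_0)).$$
\end{itemize}

For a maximal torus $T$ of $H$, put $\ft'=\ft\cap\fh'$. For a locally constant function $\alpha$ with compact support in the regular set of $\ft'$, put
$$\theta_\alpha=\int_{\ft'}\alpha(X)\hmu_X\,dX.$$
This quasi-character has compact support modulo conjugation. Indeed, it is parabolically induced from the conjugation average of a compactly supported function; see the proof of Proposition \ref{test}. By (A), the germs at $0$ of the $\theta_\alpha$ span all the $\hmu_\Oc$.

\subsection{Split elliptic classes and their weights}

Let $x\in\tG(F)$ be semisimple and $H=G_{x^2}$. Put $\delta(x)=\dim(\fg_x\cap\fh')$. It is a standard fact on involutions that
\begin{equation}\label{degree}
\delta(x)\ge N(H),\quad\text{with equality if and only if $x$ is split.}
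\end{equation}
Let $Z_x$ be the identity component of the $x$-fixed part of the center of $H$. Then $x$ is elliptic if and only if $Z_x(F)/\Lambda$ is compact. In that case we give this quotient the Haar measure $dz$ of volume one.

\begin{definition}
Let $\Gamma$ be the set of $F$-varieties $\Xc=\{hxh^{-1}:h\in H\}$, with $x\in\tG(F)$ split and elliptic, taken modulo $G(F)$-conjugation and translation by $\Lambda$. We use the maps $z\mapsto\Xc z$, for $z\in Z_x(F)$ near $1$, as charts.

The stabilizer of $\Xc$ in $G$ acts on $Z_x$ through a finite group. Outside a null set this action is trivial, and the chart is injective. There we define $d\Xc$ to be $dz$ divided by the index of $H(F)$ in the stabilizer of $\Xc$ in $G(F)$.
\end{definition}

For a regular $X\in\fh'$ with centralizer $T$ in $H$, let $\Xc_T$ be the variety of elements of $\Xc$ which act by $-1$ on $\ft'$. They all induce the same involution of $T$. Its group of fixed points $T^+$ has identity component $Z_x$. Put
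$$n_\Xc(X)=\frac{\#\{\text{$T(F)$-conjugacy classes in }\Xc_T(F)\}}{[T^+(F):Z_x(F)]}.$$

Regular nilpotent orbits exist only if $H$ is quasi-split. They then form a torsor under the finite abelian group $\Ac=\Had(F)/\mathrm{im}\,H(F)$. We separate them by means of endoscopic tori.

\begin{construction}\label{tori}
Let $H$ be quasi-split. The dual group of $\Hsc$ is adjoint. Let $\zeta$ be the element of its pinned torus on which each simple root takes the value $e^{2\pi i/h}$, where $h$ is the Coxeter number of the relevant simple factor. It is regular and Galois invariant. Its stabilizer $\Omega$ in the Weyl group is the fundamental group of the dual group, that is, the character group of the center $Z(\Hsc)$.

A character $\kappa$ of $\Ac$ is a character of $H^1(F,Z(\Hsc))$, and so a class in $H^1(F,\Omega)$. Twist the Galois action on the pinned torus by this class. We obtain an endoscopic datum with element $\zeta$ whose endoscopic group is a torus $T_\kappa$. We normalize the duality so that its transfer factor satisfies $\Delta_\kappa(X_0,\Ad(g)X)=\kappa(g)\Delta_\kappa(X_0,X)$ for $g\in\Had(F)$.

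Choose a regular $X_\kappa\in\ft_\kappa$. Let $\theta_\kappa$ be the average of the function in (C) over all $X_0$ in a small neighborhood of $X_\kappa$. It is a linear combination of functions $\theta_\alpha$. By (C), its germ at $0$ is independent of $X_\kappa$ and has the homogeneity of the regular orbits. So this germ is
$$\sum_{\Oc\ \mathrm{regular}}\Delta_\kappa(\Oc)\hmu_\Oc,$$
where $\Delta_\kappa(\Oc)$ is the value of $\Delta_\kappa(X_\kappa,\cdot)$ on the class singled out by (B). We have $\Delta_\kappa(g\Oc)=\kappa(g)\Delta_\kappa(\Oc)\neq0$. Hence the germs of the $\theta_\kappa$ form a basis of the span of the regular $\hmu_\Oc$.
\end{construction}

\begin{definition}\label{weight}
For $\Xc\in\Gamma$ and a regular nilpotent orbit $\Oc$ of $H(F)$, we put
$$w(\Xc,\Oc)=\frac{|2|^{-N(H)}}{|\Ac|}\sum_{\kappa}\sum_X\frac{\Delta_\kappa(X_\kappa,X)}{\Delta_\kappa(\Oc)}\,n_\Xc(X).$$
Here $\kappa$ runs over the characters of $\Ac$, and $X$ over the $H(F)$-classes matching $X_\kappa$.
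\end{definition}

By the orthogonality of characters, this definition is equivalent to the relations
\begin{equation}\label{inversion}
\sum_\Oc w(\Xc,\Oc)\Delta_\kappa(\Oc)=|2|^{-N(H)}\sum_X\Delta_\kappa(X_\kappa,X)\,n_\Xc(X).
\end{equation}

\begin{lemma}\label{canonical}
The weight does not depend on the elements $X_\kappa$. Thus it depends only on the isomorphism class of $(H,\Xc,\Oc)$.
\end{lemma}

\begin{proof}
The right side of \eqref{inversion} is a sum over classes of embeddings $j$ of $T_\kappa$, and $n_\Xc(jX_\kappa)$ depends only on $j$. The factor $\Delta_\kappa(X_\kappa,jX_\kappa)$ depends on $X_\kappa$ only through a product indexed by the symmetric Galois orbits of roots \cite{LS,Ko2}. So it suffices to show that the sum vanishes if there is a symmetric root $\beta$.

In that case $\beta^\vee(\zeta)=-1$, because $\zeta$ is Galois invariant and regular. The coroot $\beta^\vee$ gives a class $u\in H^1(F,T_\kappa)$ of order two with $\langle u,\zeta\rangle=-1$; see \cite[3.2]{LS}. This class comes from $H^1(F,T_\kappa[2])$. Since $T_\kappa[2]$ commutes with $\Xc_T$, twisting $j$ by $u$ preserves $n_\Xc$. It changes the sign of $\Delta_\kappa$, so the sum is zero.
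\end{proof}

\begin{remark}
Suppose that every element of $\Ac$ lifts to an element of $H(\Fb)$ whose Galois cocycle is fixed by $x$. Conjugation by the lift is then an $F$-automorphism of $(H,\Xc)$. In this case $w$ is independent of $\Oc$, and only $\kappa=1$ contributes, for which $T_\kappa$ lies in a Borel subgroup over $F$. This happens when $H$ is a product of general linear, unitary, symplectic and special orthogonal groups, since the lifts may be taken to be rescaled similitudes.
\end{remark}

\begin{example}\label{SL3}
Suppose that $H$ is semisimple and $x^2$ is central. Then $D(x)|2|^{-N(H)}n_\Xc(X)$ is $2^{\dim A_T}$ if $\Xc_T(F)$ is nonempty, and is zero otherwise. For the class of involutions in $\PGL_2$ this gives the coefficient $2$ in the introduction.

Next let $G=\SL_3$, let $G'$ be its semidirect product with $\tau(g)={}^tg^{-1}$, and let $\Xc$ be the class of $\tau$. The character $\kappa=1$ contributes $4$. For $\kappa\ne1$ the torus $T_\kappa$ is anisotropic, and exactly one of the three classes $X$ is fixed by $-\tau$. Therefore
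$$D(\tau)\,w(\Xc,\Oc)=\frac3{|F^\times/F^{\times3}|}+\begin{cases}1&\text{if }\tau\Oc=-\Oc,\\0&\text{otherwise.}\end{cases}$$
\end{example}

\subsection{Scaling and convergence}

For a quasi-character $\Theta$ we put
$$J(\Theta)=\int_\Gamma D(x)\sum_{\Oc\ \mathrm{regular}}w(\Xc,\Oc)\,c_\Oc(\Theta,x^2)\,d\Xc.$$
Only compact elements $x^2$ occur here. We now examine this integral near a semisimple element $y$, and put $H=G_y$ and $N=N(H)$.

If $x^2\in ye^{2Y}\Lambda$ with $Y\in\fh$ small, then $x$ commutes with $y$ and $Y$. So $x=x_0e^Y$ with $x_0^2\in y\Lambda$ and $Y\in\fg_{x_0}$. There are finitely many such $x_0$ modulo $H(F)$ and $\Lambda$. Unfolding the sum in the definition of $I_y$, we get
\begin{equation}\label{localJ}
J(I_y\theta)=D(y)^{-1/2}\int D(x)\sum_\Oc w(\Xc,\Oc)\,c_\Oc(\theta,2Y)\,dz.
\end{equation}
The integral is over the split elliptic classes $\Xc\ni x_0e^Y$ modulo $H(F)$ and $\Lambda$. No index appears in the measure, because the centralizer $H_Y$ of $Y$ in $H$ is connected.

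We call the part with $Y\in\fz$ the \emph{central term}. We divide the rest according to the value $\delta=\delta(x_0)$, and denote the pieces by $J_\delta(\theta)$. By \eqref{degree} we have $\delta\ge N$.

\begin{lemma}\label{scaling}
Let $a\in C_c^\infty(\fz)$ and let $\theta$ be a quasi-character on $\fh'$, both with small support. For $s\ge0$, multiplying the $\fh'$-component of $Y$ by $\varpi^s$ identifies the integrand of $J_\delta(a\otimes\theta^s)$, with its measure, with $q^{-s\delta}$ times that of $J_\delta(a\otimes\theta)$.
\end{lemma}

\begin{proof}
The substitution preserves $H_Y$ and the action of $x$ on it, and hence the weights. We have $D(x)=D(x_0)|\det(\ad Y\mid\fg_{x_0}/\fg_x)|$ and $\dim\fg_x=\dim Z_x+N(H_Y)$. So $D(x)$, the measure $dz$, and the germ $c_\Oc$ are multiplied by powers of $q^{-s}$ with exponents
$$\dim\fg_{x_0}-\dim Z_x-N(H_Y),\qquad\dim Z_x-\dim\fz^{x_0},\qquad N(H_Y).$$
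Their sum is $\delta$.
\end{proof}

\begin{lemma}\label{cancel}
For large $s$, the integrand of $J_N(a\otimes\theta_\kappa^s)$ has sum zero over each $H(\Fb)$-conjugacy class.
\end{lemma}

\begin{proof}
Here both $x_0$ and $x=x_0e^Y$ are split, and $Y\notin\fz$. Let $S$ be the identity component of the preimage of $Z_x$ in $\Hsc$. It is a nontrivial anisotropic torus which centralizes $H_Y$.

We claim that $X_*(S)$ contains a coroot of $H$. Take a maximal torus $T$ of $H_Y$ such that $x_0$ acts by $-1$ on $\ft\cap\fh_Y'$. The fixed part of $\ft'$ is $\Lie S\ne0$. As $x_0$ is split on $H$, the $(-1)$-eigenspace in $\ft'$ is not a Cartan subspace for $x_0$. Its centralizer in $\fh$ is therefore larger than $\ft$. So some root vanishes on it, and the coroot of this root lies in $X_*(S)$.

Since $H^1(F,\Hsc)$ is trivial, each $u\in H^1(F,S)$ is the coboundary of some $g\in\Hsc(\Fb)$. Conjugation by $g$ carries $(H_Y,\Xc)$ to another such pair, and is an $F$-isomorphism between them. This defines an action of $H^1(F,S)$ on the points in one $H(\Fb)$-class. It preserves $D(x)$, the measure and the weights.

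Let $W\in\fh_Y$ be regular. In the formula (C) for $\theta_\kappa^s$, replacing $W$ by $\Ad(g)W$ multiplies each term by $\langle u,\zeta_S\rangle^{\pm1}$. Here $\zeta_S$ is the image of $\zeta$ in the dual torus of $S$, under the identification attached to that term. It is nontrivial, by the claim and the regularity of $\zeta$. As $S$ is anisotropic, $\zeta_S$ defines a nontrivial character of $H^1(F,S)$. Hence the sum over $u$ of the functions $\theta_\kappa^s(\Ad(g)W)$ vanishes, and so does the sum of their germs.
\end{proof}

\begin{proposition}\label{converge}
The integral \eqref{localJ} converges absolutely after summation over $H(\Fb)$-classes. Consequently $J(\Theta)$ converges in the sense of Theorem \ref{main} for every quasi-character $\Theta$.
\end{proposition}

\begin{proof}
We use induction on $\dim H$. If $\theta$ vanishes near $\fz$, a partition of unity reduces us to smaller centralizers. So we may take $\theta=a\otimes\hmu\,1_\omega$. Here $\omega$ is a small stably invariant open and closed neighborhood of $0$ in $\fh'$ with $\varpi\omega\subset\omega$, and $\hmu$ is either a nonregular $\hmu_\Oc$ or the germ of some $\theta_\kappa$. Put $k=\dim\Oc/2<N$ in the first case and $k=N$ in the second.

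The central term is a finite sum of integrals of $a$. The part of $J_\delta$ over $\omega\smallsetminus\varpi^2\omega$ converges by induction. By Lemma \ref{scaling}, the part over $\varpi^s(\omega\smallsetminus\varpi^2\omega)$ is obtained from it by multiplying by $q^{s(k-\delta)}$. This geometric series converges unless $k=\delta=N$. In that case the summed integrand is zero by Lemma \ref{cancel}.

The last assertion follows by a partition of unity, since the set of compact elements is compact modulo conjugation.
\end{proof}

\section{A family of test characters}

Fix a semisimple $y\in G(F)$, a maximal torus $T$ of $H=G_y$, and a regular $X_0\in\ft'$. Put $N=N(H)$. For $a\in C_c^\infty(\fz)$ with small support and an elliptic $x$ with $x^2\in y\Lambda$, write $a_x=\int a(2\log z)\,dz$, where $z$ runs over a neighborhood of $1$ in $Z_x(F)$. The aim of this section is the following result.

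\begin{proposition}\label{test}
Let $\alpha$ and $a$ be supported sufficiently near $X_0$ and $0$. There are finitely many constants $\nu_\delta$, with $\delta\ge N$, such that for all large $s$ the number $\nu(I_y(a\otimes\theta_\alpha^s))$ is defined and equals $\sum_\delta\nu_\delta\,q^{-s\delta}$. Moreover,
$$\nu_N=D(y)^{-1/2}\,|2|^{-N}\Bigl(\int\alpha\Bigr)\sum_\Xc D(x)\,n_\Xc(X_0)\,a_x ,$$
where $\Xc$ runs over the split elliptic classes modulo $\Lambda$ with $x^2\in y\Lambda$.
\end{proposition}

\subsection{The elliptic case}

In this subsection we assume that $T$ is elliptic in $G$. In view of the application to Levi subgroups, we allow any orthogonal decomposition $\fh=\fz\oplus\fs$ which is stable under the centralizer of $y$ in $G'$, with $\fz$ contained in the center. We let $X_0\in\ft\cap\fs$ be regular in $\fh$.

Call a pair $(\gamma,X)\in G(F)\times\fg$ \emph{anisotropic} if it does not lie in $P(F)\times\Lie P$ for any proper parabolic subgroup $P$. This is an open condition, since flag varieties are compact. The pair $(y,X_0)$ is anisotropic, because a parabolic subgroup containing it contains $T$. Fix a compact open neighborhood $\mathcal U$ of $(y,X_0)$ consisting of anisotropic pairs.

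\begin{lemma}\label{proper}
For every compact set $\mathcal V\subset G(F)\times\fg$, the set of $g\in G'(F)$ such that $\Ad(g)\mathcal U$ meets $\mathcal V$ is bounded modulo $\Lambda_0$.
\end{lemma}

\begin{proof}
It suffices to treat $g\in G(F)$. Suppose that there is an unbounded sequence of such elements, with Cartan decompositions $k_na_nk_n'$ and corresponding points $v_n\in\mathcal U$. We may assume that $\Ad(k_n')v_n$ converges, and that some simple root tends to infinity on the dominant elements $a_n$. Since $\Ad(a_nk_n')v_n$ is bounded, the limit lies in a proper parabolic subgroup. But the limit is conjugate to a point of $\mathcal U$.
\end{proof}

Let $\xi(W)=\int_\fs\widehat\xi(X)\psi(B(X,W))\,dX$, where $\widehat\xi\in C_c^\infty(\fs)$ is supported near $X_0$. Let $\theta$ be the distribution $\int_{H(F)/\Lambda_0}\xi\circ\Ad(h)\,dh$. The Weyl integration formula gives
\begin{equation}\label{alpha}
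\theta=\int_{\ft\cap\fs}\alpha(X)\hmu_X\,dX,\qquad\alpha(X)=\vol(T(F)/\Lambda_0)\,\mu_X(\widehat\xi),
\end{equation}
where $X$ runs over a neighborhood of $X_0$ and $\mu_X$ is the orbital integral. Every $\alpha$ supported near $X_0$ arises in this way.

\begin{lemma}\label{elliptic}
If $a$ has small support and $s$ is large, then
$$\nu(I_y(a\otimes\theta^s))=D(y)^{-1/2}\sum_xD(x)\int_{H(F)/H^x(F)\Lambda^-}\int_{\fg_x}(a\otimes\xi^s)(2\Ad(h)W)\,dW\,dh .$$
Here $x$ runs over the $H(F)$-classes in $\tG(F)/\Lambda$ with $x^2\in y\Lambda$.
\end{lemma}

\begin{proof}
Put $\fq=(1-\Ad y)\fg$. Near $y$ we use the coordinates $(U,Z,Y)\mapsto e^Uye^{Z+Y}e^{-U}$ on $\fq\times\fz\times\fs$. Define $f=f_s\in C_c^\infty(G(F)/\Lambda)$ to be $b(U)a(Z)\xi^s(Y)$ in these coordinates. Here $b$ is a multiple of the characteristic function of a small lattice, with $\int b=D(y)^{-1/2}$. Fix a lattice $L\subset\fg$ and put $K_n=\exp(\varpi^nL)$. The function $f$ is bi-invariant under $K_{s+c}$, with $c$ independent of $s$.

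\emph{Step 1: decomposition of $f$.} Put $t=\lceil2s/3\rceil$, and let $\gamma\in\supp f$ be near $y$. On $K_t\gamma$ the factors $a$ and $b$ are constant. The coordinate $Y(e^W\gamma)$ is an affine function of $W$ up to an error $O(\varpi^{2t})$, which does not affect $\xi^s$. Its linear part is close to the orthogonal projection onto $\fs$. Hence $f$ is a finite linear combination of functions
$$f_{\gamma,X}(e^W\gamma)=\psi(\varpi^{-s}B(X,W)),\qquad W\in\varpi^tL,$$
each supported on one coset $K_t\gamma$, with
$$K_t\gamma\times(X+\varpi^{s-t}L^\perp)\subset\mathcal U.$$
Each $f_{\gamma,X}$ transforms on the left by a character of $K_t$. We collect the terms so that distinct terms on one coset have distinct characters.

\emph{Step 2: the conjugation average.} Let $\varphi$ be a test function which is left invariant under $\exp L_1$, for a lattice $L_1$. Suppose that $\int f_{\gamma,X}(\gamma')\varphi(g\gamma'g^{-1})\,d\gamma'\ne0$. Then $\varpi^{-s}X$ lies in the dual of $\varpi^tL\cap\Ad(g)^{-1}L_1$. It follows that
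\begin{equation}\label{meets}
\Ad(g)\mathcal U\ \text{ meets }\ \supp\varphi\times\varpi^sL_1^\perp.
\end{equation}
Only finitely many $\Lambda$-translates of a compact set are relevant here, so Lemma \ref{proper} applies. Thus $\Theta_f=\int_{G(F)/\Lambda_0}f\circ\Ad(g)\,dg$ converges as a distribution. The Jacobian of our coordinates is $D(y)$, and so $\Theta_f=I_y(a\otimes\theta^s)$.

Let $e$ be such that $f$ is bi-invariant under $U_o^{(e)}$, and let $z_e$ be the idempotent of the Bernstein center given by (U3). Then $\Theta_f(z_e\varphi)=\Theta_f(\varphi)$ for all $\varphi$. By Kazhdan's density theorem \cite{Kaz}, we obtain:
\begin{equation}\label{density}
\text{$\Theta_f(\varphi)$ depends only on the traces $\tr\pi(\varphi)$ with $\pi^{U_o^{(e)}}\ne0$.}
\end{equation}
Lemma \ref{building} now shows that $\nu(\Theta_f)$ is defined and equals $\nu_e(\Theta_f)$. In particular we may take $e=s+c'$, for any large constant $c'$ independent of $s$.

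\emph{Step 3: only finitely many facets contribute.} The test function attached to a facet in \eqref{nue} has support in a fixed compact set. By (U1) it is invariant under $\exp L_1$, with $\varpi^sL_1^\perp$ independent of $s$. Unfolding the integral over $g$ and using \eqref{meets}, we find
\begin{equation}\label{unfold}
\nu(\Theta_f)=2^{\dim A^-}\sum_{\sigma\subset\Sigma}(-1)^{\dim\sigma}\int_{\tG_\sigma/\Lambda_0}\epsilon_\sigma(x)f_{\sigma,e}(x^2)\,dx.
\end{equation}
Here $\Sigma$ is any sufficiently large finite convex subcomplex. It depends on $c'$ but not on $s$. For large $s$ we have $U_\sigma^{(e)}\subset K_t$ for all $\sigma\subset\Sigma$. So $f_{\sigma,e}$ is obtained from $f$ by keeping the terms $f_{\gamma,X}$ whose character is trivial on $U_\sigma^{(e)}$.

\emph{Step 4: only bounded $x$ contribute.} Put $t'=\lceil3s/4\rceil$. Let $x\in\tG_\sigma$ with $\sigma\subset\Sigma$, and let $W\in\varpi^{t'}L$. We have $(e^Wx)^2=e^We^{\Ad(x)W}x^2$, and both exponentials lie in $K_t$ for large $s$. Thus
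$$f_{\gamma,X}((e^Wx)^2)=\psi\bigl(\varpi^{-s}B(X+\Ad(x)^{-1}X,W)\bigr)f_{\gamma,X}(x^2).$$
The integral over $K_{t'}x$ therefore vanishes unless $x^2\in K_t\gamma\Lambda$ and $X+\Ad(x)^{-1}X\in L^\perp$. Since $x$ commutes with $x^2$, Lemma \ref{proper} then places $x$ in a set $C$ which is compact modulo $\Lambda_0$ and is independent of both $c'$ and $s$. We enlarge $C$ so that it is bi-invariant under $\Lambda_0$ and under a fixed compact open subgroup containing all the small exponentials that occur. We may restrict each integral in \eqref{unfold} to $C$.

\emph{Step 5: the sum over facets.} If $y$ is not compact, both sides of the lemma vanish. Otherwise, there is a fixed finite set of points of $\Bc$ such that every $x\in C$ with $x^2$ near $y\Lambda$ fixes one of them. We choose $c'$ so large that $f$ is invariant under the groups $U^{(e)}$ of these points, and we choose $\Sigma$ to contain them.

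Fix such an $x$ and a term $f_{\gamma,X}$. By (U2), the facets of $\Sigma$ at which this term is kept form a convex subcomplex $\Sigma'$. If $x$ stabilizes $\sigma$, then $(-1)^{\dim\sigma}\epsilon_\sigma(x)=(-1)^{\dim\sigma^x}$. So the coefficient of $f_{\gamma,X}(x^2)$ in \eqref{unfold} is the Euler characteristic of the nonempty compact convex set $\Sigma'\cap\Bc^x$, which is $1$. (Convexity is used in this way in \cite{MS,BKV}.) We conclude that
$$\nu(\Theta_f)=2^{\dim A^-}\int_{C/\Lambda_0}f(x^2)\,dx.$$

\emph{Step 6: descent.} An element whose square is in $\supp f$ has the form $e^Uh\,xe^W\,h^{-1}e^{-U}$, with $x$ as in the statement, $h\in H(F)/H^x(F)$, and $W\in\fg_x$ such that $\Ad(h)W$ is small. The Jacobian is $D(x)$. Conjugation by $\lambda\in\Lambda^-$ is translation by $\lambda^2$, which absorbs the factor $2^{\dim A^-}$. So we obtain the asserted formula, with the restriction $hxh^{-1}\in C$.

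By Fourier inversion, the inner integral vanishes unless $hxh^{-1}$ sends some $X\in\supp\widehat\xi$ to $-X$. In that case $hxh^{-1}\in C$ by the definition of $C$. Hence the restriction can be dropped.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition \ref{test}]
Let $M$ be the centralizer of $A_T$ in $G$, and let $P$ be a parabolic subgroup with Levi factor $M$ and nilradical $\fn$. Put $H_M=H\cap M$ and $\fs=\fh'\cap\Lie M$. Choose $\xi$ on $\fs$ which gives $\alpha$ in \eqref{alpha}, and let $\theta$ be the resulting quasi-character on $\fs$.

The function $\hmu_X$ for $H$ is parabolically induced from that for $H_M$ \cite{HC}. After multiplication by square roots of Weyl discriminants, both $I_y$ and parabolic induction are given by summation over the fibers of a map of regular conjugacy classes. They therefore commute, and
$$I_y(a\otimes\theta_\alpha^s)=q^{-s(N-N(H_M))}\Ind_P^G\,I_y^M(a\otimes\theta^s).$$
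By Lemmas \ref{building} and \ref{induction}, the constant term of $\varphi_e$ along $P$ has trace $\nu^M(\rho)$ on all irreducible $\rho$ in any given finite set of Bernstein components, once $e$ is large. By \eqref{density} for $M$, whose proof does not involve $\tM$, it follows that
$$\nu(I_y(a\otimes\theta_\alpha^s))=q^{-s(N-N(H_M))}\,\nu^M(I_y^M(a\otimes\theta^s)).$$
If $\tM(F)$ is empty, this is zero. So is the asserted value of $\nu_N$, since an elliptic element of $\Xc_T(F)$ lies in $\tM(F)$.

Otherwise we apply Lemma \ref{elliptic} to $M'$. Let $x$ index one of its terms, and let $\fs^\pm$ be the eigenspaces of $x$ in $\fs$. The inner integral is
$$q^{-s\dim\fs^+}|2|^{-\dim\fs^+}\int_{\fz^x}a(2Z)\,dZ\int_{\fs^-}\widehat\xi(\Ad(h)X)\,dX.$$
Since $x$ interchanges $\fn$ and its opposite, we have $\dim\fs^++N-N(H_M)=\delta(x)$. Together with \eqref{degree}, this proves the first assertion and shows that $\nu_N$ comes from the split $x$.

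Let $x$ be split. Then a regular element of $\fs^-$ lies in a Cartan subalgebra of $\fs$ contained in $\fs^-$. The Jacobian in the Weyl integration formula for $\fs^-$ is the square root of that for $\fs$. We combine this formula with the integral over $h$ and the sum over $x$. The result is a sum over the $T(F)$-classes of elements $x\in\tM(F)/\Lambda$ with $x^2\in y\Lambda$ which act by $-1$ on $\ft'$. These are exactly the elements of the sets $\Xc_T(F)$ in the proposition. By \eqref{alpha}, each of them contributes
$$\vol(T(F)/T^x(F)\Lambda^-)\int\mu_X(\widehat\xi)\,dX\int_{\fz^x}a(2Z)\,dZ=\frac{a_x\int\alpha}{[T^x(F):Z_x(F)]},$$
multiplied by the factor $D(x)D(y)^{-1/2}|2|^{-N(H_M)}$ computed in $M$.

This factor equals $D(x)D(y)^{-1/2}|2|^{-N}$ computed in $G$. Indeed, $x$ interchanges $\fn$ and its opposite. So on the part of their sum complementary to $\fh$ we have $|\det(1-\Ad x)|=|\det(1-\Ad y)|^{1/2}$. On the part inside $\fh$, the eigenvalue $-1$ has multiplicity $N-N(H_M)$.
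\end{proof}

\section{Proof of the main theorem}

\begin{theorem}\label{general}
For every quasi-character $\Theta$ on $G(F)/\Lambda$, the number $\nu(\Theta)$ is defined and equals $J(\Theta)$. In particular, $\nu(\pi)=J(\Theta_\pi)$ for every representation $\pi$ of finite length with a central character.
\end{theorem}

\begin{proof}
Both sides depend only on the restriction of $\Theta$ to the open and closed set of compact elements. So we may assume that $\Theta$ has compact support modulo conjugation. Let $Q_d$ be the space of such quasi-characters which vanish near every semisimple $y$ with $\dim G_y>d$. We prove the theorem on $Q_d$ by induction on $d$, starting from $Q_{-1}=0$.

Let $\Theta\in Q_d$. The semisimple classes $y$ in its support with $\dim G_y=d$ form a compact set. Near $y$ this set is contained in $ye^{\fz}$, and the germ of $\Theta$ is constant along $ye^{\fz}$. By a partition of unity, $\Theta$ is congruent modulo $Q_{d-1}$ to a finite sum of functions $I_y(a\otimes\theta)$, where $a$ has as small a support as we wish. Only the germ of $\theta$ at $0$ matters modulo $Q_{d-1}$. Put $N=N(G_y)$. It suffices to treat
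$$\Theta_s=q^{sk}I_y(a\otimes\theta^s)$$
for large $s$ in the following two cases.
\begin{enumerate}
\item The function $\theta$ is a linear combination of functions $\theta_\alpha$, its germ is a nonregular $\hmu_\Oc$, and $k=\dim\Oc/2<N$.
\item The function $\theta$ is $\theta_\kappa$, and $k=N$.
\end{enumerate}
By Proposition \ref{test}, $\nu(\Theta_s)$ is defined. The differences $\Theta_s-\Theta_{s'}$ lie in $Q_{d-1}$. Hence $\nu(\Theta_s)-J(\Theta_s)$ is independent of $s$, and we may compute it by letting $s$ tend to infinity.

In the first case, $\nu(\Theta_s)$ tends to zero by Proposition \ref{test}. The central term of $J(\Theta_s)$ vanishes, and the other terms tend to zero by Lemma \ref{scaling}.

In the second case, Proposition \ref{test} shows that $\nu(\Theta_s)$ tends to
$$D(y)^{-1/2}\sum_\Xc D(x)\,a_x\,|2|^{-N}\sum_X\Delta_\kappa(X_\kappa,X)\,n_\Xc(X).$$
In $J(\Theta_s)$, the terms with $\delta>N$ tend to zero by Lemma \ref{scaling}, and the term with $\delta=N$ vanishes by Lemma \ref{cancel}. What remains is the central term
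$$D(y)^{-1/2}\sum_\Xc D(x)\,a_x\sum_\Oc w(\Xc,\Oc)\Delta_\kappa(\Oc).$$
The two limits agree by \eqref{inversion}. This completes the induction. The assertion on $\pi$ follows from Lemma \ref{building}.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{general}, Lemma \ref{discrete} and Proposition \ref{converge}.

\section{Applications to inner forms}

\subsection{Twists of odd order}

By Kottwitz \cite{Ko1}, $H^1(F,G)$ is functorially the torsion subgroup of the Galois coinvariants of $\pi_1(G)$. If $b\in H^1(F,G)$ is fixed by $\tau$, the twist $G'_b=G_b\sqcup\tG_b$ again has an $F$-point in its second component.

\begin{theorem}\label{odd}
Suppose that $b$ is fixed by $\tau$ and has odd order. Let $\Theta=\sum n_\pi\Theta_\pi$ and $\Theta_b=\sum n_{\pi'}\Theta_{\pi'}$ be linear combinations of discrete series characters of $G(F)$ and $G_b(F)$ which agree at stably conjugate strongly regular elements. Then
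$$\sum n_\pi c(\pi)=\sum n_{\pi'}c(\pi').$$
\end{theorem}

\begin{proof}
We show that $J(\Theta)=J(\Theta_b)$ by comparing the sums over one geometric conjugacy class. Let $\Xc\ni x$ be a point of $\Gamma$ whose stabilizer centralizes $Z_x$; almost every point has this property. Then the tori $Z_x$ of all points in the same geometric class are canonically isomorphic over $F$.

Let $T$ be a maximal torus of $H=G_{x^2}$ such that $x$ acts by $-1$ on $\ft'$. After inverting $2$, the lattice $X_*(Z_x)=X_*(T)^x$ surjects onto $\pi_1(G)^\tau$. The induced surjection on Galois coinvariants has finite kernel, because $x$ is elliptic. It is therefore surjective on torsion. So $b$ is the image of a class $u\in H^1(F,Z_x)$. We fix one such $u$ for the geometric class.

Twisting by $u$ takes each point of this class for $G'$ to a point for $G'_b$, and twisting by $u^{-1}$ is the inverse operation. The same argument applies if we start from a point for $G'_b$. The twist does not change $H$, $\Xc$ or the stabilizer of $\Xc$, since $Z_x$ centralizes all of them. It therefore preserves the measure and the weights. Corresponding strongly regular elements of $H(F)$ are stably conjugate, so it also matches the germs of $\Theta$ and $\Theta_b$.
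\end{proof}

Corollary \ref{introcor} is a special case. For example, let $G$ be split and adjoint of type $E_6$, so that $H^1(F,G)=\Zbb/3\Zbb$. Generic self-dual representations of $G(F)$ are orthogonal by \cite{Pr1}. Hence a self-dual discrete series representation of the nonsplit inner form is orthogonal whenever its character matches that of a generic discrete series representation of $G(F)$.

\subsection{Central simple algebras}

We finally deduce Theorem \ref{known}. Let $\pi_0$ be the Jacquet--Langlands transfer of $\pi$ to the split group, so that $\Theta_\pi=(-1)^{n-m}\Theta_{\pi_0}$ at matching elements \cite{DKV}.

\begin{proof}[The self-dual case]
Here $D$ has center $F$. If $x$ is elliptic, then $K=F[x^2]$ is a field. If $x$ is also split, the centralizer of $K$ has degree one or two over $K$, since $\GL_k$ has no split inner involution for $k>2$.

Degree one gives the integral of $D(x)\Theta_\pi(x^2)$ over the regular elliptic classes. By \eqref{FS} it equals $(-1)^{m-1}c(\pi_1)$, where $\pi_1$ is the transfer of $\pi$ to a division algebra of index $n$.

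In degree two, $H$ is quasi-split exactly when $m$ is even. Then $H=\GL_2(K)$, and each generator $y$ of $K$ is the square of a single class $\Xc$. We have $w=|2|^{-n/2}$ and $D(x)=|2|^nD(y)^{1/2}$. Changing the variable from $x$ to $y$ turns this term into
$$2\sum_{[K:F]=n/2}|\mathrm{Aut}(K/F)|^{-1}\int_{K^\times/\Lambda}D(y)^{1/2}c_\Oc(\Theta_{\pi_0},y)\,dy,$$
with $dy$ of volume one. By the multiplicity formula of \cite{BW1}, this is twice the dimension $\mathrm{Sh}(\pi_0)$ of the space of Shalika functionals.

Thus $c(\pi)=c(\pi_1)$ for odd $m$, and $c(\pi)=2\,\mathrm{Sh}(\pi_0)-c(\pi_1)$ for even $m$. We know that $c(\pi_0)=1$ by \cite{Pr1}. If $n$ is odd, it follows that $c(\pi)=1$. If $n$ is even, it follows that $c(\pi)=(2\,\mathrm{Sh}(\pi_0)-1)^m$. The dimension $\mathrm{Sh}(\pi_0)$ is one when $\phi$ is symplectic and zero otherwise \cite{Mat,KR,Hen}. Since $mr\equiv m\pmod 2$ for even $n$, we obtain the formula.
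\end{proof}

\begin{proof}[The conjugate self-dual case]
Here the center of $D$ is a quadratic extension $E$ of $F$, with quadratic character $\eta$. The group $G'(F)$ is the normalizer of $\GL_m(D)$ in the unit group of a central simple $F$-algebra of degree $2n$ and invariant $r/2d$.

The element $\tau$ interchanges the two geometric factors of $G$, so $x$ is split only if $y=x^2$ is regular. The elliptic classes $\Xc$ correspond to generators $y$ of extensions $K/F$ of degree $n$ for which the quaternion algebra $(K\otimes E/K,y)$ is the centralizer of $K$. This condition means that $\eta(N_{K/F}y)=(-1)^{mr}$. We have $w=1$ and $D(x)=|2|^nD(y)^{1/2}$. Hence
$$c(\pi)=(-1)^{n-m}\int\bigl(1+(-1)^{mr}\eta(\det y)\bigr)D(y)^{1/2}\Theta_{\pi_0}(y)\,dy,$$
where the integral is over the regular elliptic classes of $\GL_n(F)/\Lambda$.

By the multiplicity formula of \cite{BP}, this is $(-1)^{n-m}(m_1+(-1)^{mr}m_\eta)$, where $m_\chi=\dim\mathrm{Hom}_{\GL_n(F)}(\pi_0,\chi\circ\det)$. The pair $(m_1,m_\eta)$ is $(1,0)$ if $c(\phi)=1$ and $(0,1)$ if $c(\phi)=-1$ \cite{Kab,AR,Hen}. Since $n-m\equiv(n-1)mr\pmod2$, the formula follows.
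\end{proof}

\end{document}
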